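\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\sur}{\twoheadrightarrow}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\R}{\mathbb R}
\newcommand{\BA}{\mathbb A}\newcommand{\BP}{\mathbb P}
\newcommand{\BI}{\mathbb I}\newcommand{\BJ}{\mathbb J}
\newcommand{\CG}{\mathcal G}\newcommand{\CE}{\mathcal E}
\newcommand{\CL}{\mathcal L}\newcommand{\CP}{\mathcal P}
\newcommand{\m}{\mathfrak m}\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\hgt}{height}
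\DeclareMathOperator{\fib}{fib}

\title{Homotopy Obstructions over Arbitrary Regular Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $A$ be a noetherian ring of dimension $d$ and $I$ an ideal. Nori proposed two ways to measure whether a surjection $\omega:A^n\sur I/I^2$ lifts to a surjection $A^n\sur I$. One is to take the class $\zeta(I,\omega)$ up to homotopy, in a set $\pi_0(Q_{2n})(A)$. The other is to take a class in a group of cycles, which became the Euler class group $E^n(A)$ of Bhatwadekar and Sridharan \cite{BS1,BS2}. Behind both lies the following conjecture, which we give in the form used in \cite{BK}. Nori posed it for smooth affine algebras.

\begin{conjecture}[Homotopy Conjecture]\label{nori}
Let $A$ be a regular ring of dimension $d$ and $P$ a projective $A$-module of rank $n$, with $2n\ge d+3$. If $I\subseteq A[T]$ is an ideal of height $n$, then every surjection $P[T]\sur I/I^2T$ lifts to a surjection $P[T]\sur I$.
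\end{conjecture}

Bhatwadekar and Keshari \cite{BK} proved this for $A$ essentially smooth over an infinite perfect field. Neither the regularity nor the inequality can be dropped \cite[Examples 6.4, 3.15]{BS1}.

Mandal and Mishra \cite{MM1} considered regular rings containing a field $k$ with $1/2\in k$. For $2n\ge d+2$, they made $\pi_0(Q_{2n})(A)$ a group and constructed a surjection $\rho:E^n(A)\sur\pi_0(Q_{2n})(A)$. They proved that $\rho$ is injective if, moreover, $k$ is infinite and perfect, $A$ is essentially smooth over $k$, and $2n\ge d+3$. Asok and Fasel \cite[Theorem 1]{AF} obtain the isomorphism for $2n\ge d+2$, for smooth algebras over an infinite field of characteristic not $2$. We remove every hypothesis on $A$ other than regularity. In particular, $A$ may be ramified of mixed characteristic.

\begin{theorem}\label{main}
Let $A$ be any regular ring of dimension $d$, and let $n\ge2$ satisfy $2n\ge d+2$. Then $\pi_0(Q_{2n})(A)$ is an abelian group, in which
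\begin{equation}\label{rule}
\zeta(I,\omega_I)+\zeta(J,\omega_J)=\zeta(IJ,\omega_I\star\omega_J)
\end{equation}
for comaximal ideals $I,J$ of height at least $n$, and
$$\rho:E^n(A)\longrightarrow\pi_0(Q_{2n})(A)\quad\text{is an isomorphism.}$$
\end{theorem}

The range is optimal. For $2n=d+1$ and $n\ne3,7$, there is a smooth real algebra for which no operation satisfies (\ref{rule}) (Example \ref{sharp}). Our method also settles Nori's conjecture.

\begin{theorem}\label{mainNori}
Conjecture \ref{nori} holds for every regular ring.
\end{theorem}

Both theorems rest on the fact that, over a regular ring, every homotopy in the quadric is given by elementary orthogonal transformations (Theorem \ref{orbit}). As in \cite{MM1}, this requires a form of Lindel's theorem \cite{L}. The method of Lindel and Popescu \cite{Po} stops at unramified rings. For ramified rings, the latest result we can quote is Li's \cite{Li}, on projective modules when $d\le3$. We therefore prove what we need in Theorem \ref{lindel}, and this takes up most of the article.

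\begin{remark}
Several ideas are borrowed. Extending functors from smooth rings by resolutions follows Bhatt and Lurie (see \cite[Appendix A]{EHKSY}). Descent along toric blow-ups follows \cite{CHWW}, and testing on valuation rings follows \cite{EHIK}. The polynomials of least degree in \S\ref{discs} are the key polynomials of MacLane and Vaqui\'e \cite{ML,Va}, used one variable at a time in the spirit of \cite{Te}. The elementary action on $Q_{2n}$ was brought to this subject by Fasel \cite{F}. The map $\chi$ of \S\ref{invol} is a variant of the Segre class of Murthy and of Das and Sridharan \cite{DS}.
\end{remark}

Section \ref{prelim} fixes notations and lists the results we quote. Section \ref{secLindel} proves the ramified version of Lindel's theorem, and Section \ref{homot} applies it to homotopies. Section \ref{invol} constructs the inverse of $\rho$. The main theorems are proved in Section \ref{group}. An appendix collects facts about sheaves.

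\section{Notations and Preliminaries}\label{prelim}

Rings are commutative. Regular rings are noetherian of finite dimension. They are finite products of domains, so it suffices to treat domains.

\begin{notations}
Let $A$ be a noetherian domain and $P$ a projective $A$-module of rank $n\ge2$. The unit ideal has infinite height.

A \emph{local orientation} is a pair $(I,\omega)$ with $\omega:P\sur I/I^2$. Orientations of comaximal ideals combine to an orientation $\omega_I\star\omega_J$ of $IJ$. If $f:P\to I$ lifts $\omega$, we also write $(I,f)$. Then $f(P)=I\cap J$ for a unique ideal $J$ comaximal with $I$, called the \emph{residual} of $f$, and $f$ orients $J$ as well. Put
$$Q(P)=\{(s,f,g)\in A\times P^*\times P:\ f(g)=s(1-s)\}.$$
For $v=(s,f,g)$ write
$$\BI(v)=f(P)+As,\qquad \Gamma(v)=(1-s,f,g),\qquad \BJ(v)=\BI(\Gamma v).$$
Let $\pi_0(Q(P))$ be the quotient of $Q(P)$ by the relations $H(0)\sim H(1)$, for $H\in Q(P[T])$. The map $v\mapsto(\BI(v),f)$ is onto the set of local orientations, and the class $\zeta(I,\omega)\in\pi_0(Q(P))$ of a preimage of $(I,\omega)$ is independent of the preimage \cite[\S2]{MM2}. For $P=A^n$ we write $Q_{2n}(A)$ and $\pi_0(Q_{2n})(A)$.

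The group $E(P)$ is generated by the orientations $(I,\omega)$ with $V(I)$ connected and $\hgt I=n$. Any orientation of height at least $n$ has a class $[I,\omega]$, the sum of its connected components. The relations are $[I,\omega]=0$ when $\omega$ lifts to a surjection $P\sur I$. Thus $E(A^n)$ is the group $E^n(A)$ of \cite[Appendix A]{MM1}.
\end{notations}

We use the theorem of Eisenbud and Evans \cite[Theorem A]{EE} in this form.

\begin{lemma}[Moving Lemma]\label{moving}
Let $B$ be noetherian, let $f$ be a section of a vector bundle of rank $m$ on an open subset of $\Spec B$, and let $W$ be a $B$-module of sections generating the bundle. For some $w\in W$, the section $f+w$ vanishes at no prime of height less than $m$.
\end{lemma}

Let $G$ be a split, simply connected, simple group scheme over $\Z$, and let $E_G$ be the subgroup generated by the root elements. We quote four results.
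\begin{enumerate}
\item[(C1)] If $B$ is a valuation ring or a smooth $\Z$-algebra, every Nisnevich locally trivial $G$-torsor over $B[T]$ is extended from $B$ (\cite{GL}, with Quillen patching \cite[II, 3.2.5]{AHW}).
\item[(C2)] If $B$ is local, a $G$-torsor on $\BP^1_B$ that is trivial on the closed fibre and along a section is trivial \cite[Proposition 3.1]{CF}.
\item[(C3)] If $G$ has rank at least $2$, then $G=E_G$ on $\Z[X_1,\dots,X_m]$ \cite{St}.
\item[(C4)] Let $G$ have rank at least $2$, let $B$ be a domain, $0\ne a\in B$, and $\sigma(U)\in E_G(B_a[U])$ with $\sigma(0)=1$. Given $k$, for large $l$ the element $\sigma(a^lU)$ is a product of root elements with parameters in $a^kB[U]$ (the dilation principle; see \cite{Ab,PS}).
\end{enumerate}

\section{A Ramified Version of Lindel's Theorem}\label{secLindel}

In this section rings need not be noetherian. With $G$ as above, write
$$\CG(A)=\ker\big(G(A[T])\xrightarrow{T=0}G(A)\big),\qquad \CG(A,I)=\ker\big(\CG(A)\to\CG(A/I)\big).$$

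\begin{theorem}\label{lindel}
Let $R$ be a regular local ring.
\begin{enumerate}
\item Every Zariski locally trivial $G$-torsor over $R[T]$ is trivial.
\item If $G$ has rank at least $2$, then $\CG(R)\subseteq E_G(R[T])$.
\end{enumerate}
\end{theorem}

The plan is as follows. We introduce a functor $\Phi$ that records lifts to polynomial rings over $\Z$. We show that on regular rings $\Phi$ is determined by its values on valuation rings. Over valuation rings, the Bruhat--Tits building then provides coherent lifts.

\subsection{A derived functor}

Fibres and limits of spaces are taken in the homotopy sense. Geometric realization preserves fibre products whose base is connected in each degree \cite[5.5.6.17]{Lu}; we use this freely. For a functor $F$ to pointed spaces, put $F(A,I)=\fib(F(A)\to F(A/I))$.

Let $\Phi$ be the nonabelian derived functor of the classifying space $B\CG$. So
$$\Phi(A)=|B\CG(S_\bullet)|$$
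for a simplicial resolution $S_\bullet\to A$ by polynomial rings over $\Z$. This space is connected, its fundamental group is a quotient of $\CG(S_0)$, and $\Phi$ commutes with filtered colimits.

Call $S$ \emph{acyclic} if $\Phi(S)\to B\CG(S)$ is an equivalence. Filtered colimits of acyclic rings are acyclic. Derived functors commute with realizations, so any resolution by acyclic rings computes $\Phi$. If $S_\bullet\to A$ and $S_\bullet/I_\bullet\to A/I$ are such resolutions, and each $S_j\to S_j/I_j$ has a ring section, then
\begin{equation}\label{rel}
\Phi(A,I)=|B\CG(S_\bullet,I_\bullet)|.
\end{equation}

\begin{lemma}\label{zar}
Localizations of polynomial rings over $\Z$ are acyclic, and $\Phi$ is a Zariski sheaf on affine schemes.
\end{lemma}
\begin{proof}
Let $S$ be a polynomial ring, $a\in S$, and $S_\bullet\to S_a$ a cofibrant resolution by polynomial $S$-algebras. The substitution $T\mapsto aT$ is a homotopy equivalence of $\CG(S_\bullet)$, because $a$ is invertible in $\pi_0S_\bullet$. The colimit of its iterates is $\CG((S_\bullet)_a)$. Now $(S_\bullet)_a$ is a cofibrant resolution of $S_a$ over itself, hence simplicially homotopy equivalent to $S_a$. So $\CG(S_\bullet)\simeq\CG(S_a)$.

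By (C1), $\CG(S_{a(1-a)})=\CG(S_a)\CG(S_{1-a})$. Hence $B\CG$ takes the covering of $\Spec S$ by $D(a)$ and $D(1-a)$ to a cartesian square. By realization, so does $\Phi$ for any ring and any element $a$. Every covering by two principal open sets is refined by one of these, so it also gives a cartesian square. This suffices \cite[I, 2.3.2 and 3.2.5]{AHW}.
\end{proof}

Let $\Phi^\sharp$ be the rh-sheafification of $\Phi$ (see the appendix). Call $A$ \emph{good} if $\Phi(A)\to\Phi^\sharp(A)$ is an equivalence. Valuation rings are good. A ring of finite dimension is good if its local rings are. If $A/I$ is good, then $A$ is good exactly when $\Phi(A,I)\to\Phi^\sharp(A,I)$ is an equivalence, since $\Phi(A/I)$ is connected.

\begin{lemma}\label{exc}
Let $A$ be a domain with noetherian spectrum and finite valuative dimension. Let $0\ne t\in A$ and let $\p$ be an ideal with $t\p=\p$. Then $F(A,\p)\simeq F(A_t,\p)$ for $F=\Phi$ and $F=\Phi^\sharp$.
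\end{lemma}
\begin{proof}
Consider pairs consisting of a $\Z[t]$-algebra and an ideal on which $t$ acts bijectively. The free pair on sets $Y,X$ is $S=\Z[t][Y][X/t^j:j\ge0]$, with $I$ generated by all $X/t^j$. The bar resolution of $(A,\p)$ by free pairs resolves both $A$ and $\p$. The rings $S$, $S/I$, $S_t$, $S_t/I$ are acyclic, and $\CG(S,I)=\CG(S_t,I)$. By (\ref{rel}), the assertion for $\Phi$ follows, for any domain $A$.

For $\Phi^\sharp$, Lemma \ref{valtest} reduces us to comparing $\Phi^\sharp(W,\p W)$ and $\Phi^\sharp(W_t,\p W_t)$, for valuation rings $W$ over $A$. If $t=0$ in $W$, both are contractible. Otherwise we replace $\p W$ by its radical $\mathfrak q$, which satisfies $t\mathfrak q=\mathfrak q$. The rings $W,W/\mathfrak q,W_t,W_t/\mathfrak q$ are valuation rings or zero, so the assertion for $\Phi$ applies.
\end{proof}

\subsection{Descent along blow-ups}

\begin{lemma}\label{toric}
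Let $X=\Spec\Z[\N^a\times\Z^b]$, and let $Y\to X$ be a proper birational map of normal toric schemes that is an isomorphism outside a closed set $Z\subseteq X$. A Zariski locally trivial $G$-torsor $\CE$ on $Y\times\BA^1$ is trivial if it is trivial on $Y\times0$ and on $(Y\times_XZ)_{\rm red}\times\BA^1$.
\end{lemma}
\begin{proof}
By \cite{DP}, $Y$ is dominated by a sequence of blow-ups of $X$ in smooth toric centres of codimension two. Sections of $\CE$ descend along proper birational maps to the normal scheme $Y$. So we may assume that $Y$ is such a sequence.

The torsor has the following property: for every field $\kappa$, it is trivial on every map $\BP^1_\kappa\to Y\times\BA^1$ that lies over a $\kappa$-point of $X\times\BA^1$. Let $q$ be the last blow-up, times $\BA^1$. Let $F\cong\BP^1$ be its fibre over a point of the centre, with maximal ideal $\m$. The sheaves $\m^j\mathcal O/\m^{j+1}\mathcal O$ on $F$ are globally generated, so they have no $H^1$. A trivialization on $F$ therefore extends to the formal neighbourhood, and it algebraizes over the completed local ring. By flat base change, $\Spec q_*\mathcal O_\CE$ is a torsor whose pullback is $\CE$. It has the same property, since lines lift through $q$.

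Continuing, $\CE$ descends to a torsor on $X\times\BA^1$ that is trivial over every residue field, hence Nisnevich locally. It is trivial on $X\times0$, so it is trivial by (C1).
\end{proof}

\begin{lemma}\label{blow}
Suppose regular rings of dimension less than $d$ are good. Let $A$ be a regular local ring of dimension at most $d$, and let $x,y$ be part of a regular system of parameters. If the local rings of $A[y/x]$ and $A[x/y]$ are good, so is $A$.
\end{lemma}
\begin{proof}
Put $I=(x,y)$. Let $A_0,A_1,A_{01}$ be the rings of the two charts and of their intersection. It suffices to prove
$$F(A,I)\simeq F(A_0,IA_0)\times_{F(A_{01},IA_{01})}F(A_1,IA_1)$$
for $F=\Phi^\sharp$ and $F=\Phi$. The first case is rh-descent. For the second, (\ref{rel}) reduces us to the same formula for $B\CG(-,I)$ and a polynomial ring $S$ over $\Z[x,y]$.

Given $\gamma\in\CG(S_{01},I)$, Lemma \ref{toric} gives $\gamma=\delta_0^{-1}\delta_1$ with $\delta_i\in\CG(S_i)$. On the exceptional divisor $\BP^1_{S/I}$, the $\delta_i$ glue to an element of $\CG(S/I)\subseteq\CG(S)$. Dividing by it, we get $\delta_i\in\CG(S_i,I)$. So the fibre product is connected. Its fundamental group is $\CG(S,I)$, as required.
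\end{proof}

We also need a limit of blow-ups that compares one element with many constants at once.

\begin{definition}
A \emph{system of constants} is a torsion free abelian group $L$, written multiplicatively, with a homomorphism $\nu:L\to\R$ of countable image and an element $t$ with $\nu(t)>0$. Put $L_+=\{\nu\ge0\}$, and let $\Delta$ be the $\mathbb Q$-span of $\nu(L)$. An \emph{$L$-domain} is a domain $D$ with a monoid map $L_+\to D\setminus0$. We write $N$ for its ideal generated by the constants with $\nu>0$. For real $\varepsilon>0$, we write $D/\varepsilon$ for its quotient by the constants with $\nu\ge\varepsilon$.
\end{definition}

\begin{construction}\label{radii}
Let $D=\bigcup D_i$ be the union of a chain of $L$-domains, possibly with a largest member. Let $f\ne0$ be in its fraction field. Suppose we have constants $c_i$ such that $f/c_i\in D_i$, the ring $D_i/(f/c_i)$ has no $t$-torsion, and $\nu(c_i)$ is nondecreasing, with finite supremum $\beta$.

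On $\tilde L=L\times f^{\Z}$ put $\nu_\lambda(cf^j)=\nu(c)+j\lambda$. For an interval $J\subseteq\R$, or a point, let
$$M_J=\{m\in\tilde L:\ \inf_{\lambda\in J}\nu_\lambda(m)\ge0\},\qquad N_J=\{m\in\tilde L:\ \inf_{\lambda\in J}\nu_\lambda(m)>0\}.$$
A left end point written $\beta^\flat$ means that we take the union over the left end points $\nu(c_i)$. The \emph{whole interval} $[\beta^\flat,\infty)$ has monoid $M=\bigcup_iL_+\times(f/c_i)^{\N}$, which maps to $D$. Put $M_\infty=\bigcup_\lambda M_{[\lambda,\infty)}$ and
$$D_J=D\otimes_{\Z[M]}\Z[M_J].$$

For any $M$-stable subset $W\subseteq\tilde L$, the complex $D\otimes^{\mathbf L}_{\Z[M]}\Z[W]$ is a module without $t$-torsion. To see this, we may assume that $M=L_+\times f^{\N}$ and that $W$ is finitely generated. Adjoin the generators in decreasing order of their degree in $f$. This exhibits the complex as an iterated extension of $D$ and of modules $D/f^j$.

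Thus the $D_J$ are overrings of $D$, and $D_J$ and $D_J/N_J$ are also the derived tensor products. For real $\lambda\ge\beta$, the ring $D_\lambda$ is an $(\tilde L,\nu_\lambda)$-domain, while $D_\infty$ is an $L$-domain. Put $\bar D=D/(N,\text{ all }f/c_i)$. If $\lambda$ exceeds every $\nu(c_i)$, then
\begin{equation}\label{fibre}
D_\lambda/N=\bar D[u^{\pm1}]\ \ (\lambda\in\Delta),\qquad D_\lambda/N=\bar D\ \ (\lambda\notin\Delta),
\end{equation}
where $u$ generates $\ker\nu_\lambda/\ker\nu$. If $\beta=\nu(c_i)$ for some $i$, then $D_\beta=D[c_i/f]$.
\end{construction}

A \emph{lifting problem} over an $L$-domain $A$ is a commutative square from $\partial\Delta^k\subset\Delta^k$ (simplices, $k\ge0$) to $\Phi(A,N)\to\Phi^\sharp(A,N)$. For a pair $(A',N')$ under $(A,N)$, let $\Theta(A')$ be the space of solutions of the induced problem. The functor $\Theta$ is a Zariski sheaf and commutes with filtered colimits.

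\begin{proposition}\label{descent}
Apply Construction \ref{radii} to an $L$-domain $A$ of finite valuative dimension, with $A_t$ and $A/N$ noetherian. Suppose $\Theta(A_\lambda)$ is nonempty for all $\lambda\in[\beta,\infty]$, and contractible for real $\lambda\notin\Delta$. Then $\Theta(A)$ is nonempty.
\end{proposition}
\begin{proof}
A \emph{subdivision} is a finite set of points $\lambda_1<\dots<\lambda_k$ of $\Delta$ that exceed every $\nu(c_i)$. It cuts the whole interval into closed pieces $J_0,\dots,J_k$. For a presheaf $F$ on pieces and subdivision points, let $\check F$ be the colimit, over all subdivisions, of
$$F(J_0)\times_{F(\lambda_1)}F(J_1)\times_{F(\lambda_2)}\dots\times_{F(\lambda_k)}F(J_k).$$
A \emph{germ} is a compatible choice of a piece in every subdivision. The germs are $\infty$, the points $\lambda\notin\Delta$, and the one-sided germs $\lambda\pm$ at points of $\Delta$. By compactness, if $F$ has nonempty stalks at all germs, then it is nonempty on every piece of some subdivision. Apply this to spaces of solutions of lifting problems. It follows that a map $F\to F'$ which is an equivalence at all germs and subdivision points induces an equivalence $\check F\to\check F'$.

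\emph{Step 1: finite levels.} A submonoid of a torsion free abelian group that contains $m$ or $m^{-1}$ for every $m$ is a filtered union of monoids $\N^a\times\Z^b$, by toric resolution. This applies to $L_+$ and to the monoids of points and germs. So $M$ is such a union too.

Fix a subdivision, and choose $u_j\in\tilde L$ of positive degree in $f$ with $\nu_{\lambda_j}(u_j)=0$. For a large submonoid $M'\cong\N^a\times\Z^b$ of $M$, the hyperplanes $u_j=0$ cut the dual cone of $M'$ into a chain of $k+1$ cones. This gives a toric modification $Y'\to\Spec\Z[M']$ which is an isomorphism where $t\ne0$. As $M'$ grows, the monoids of its charts exhaust the $M_{J_j}$, and those of their overlaps exhaust the $M_{\lambda_j}$. Also $N_J$ is the radical of $t$ in $M_J$. By rh-descent and passage to the limit, $\Phi^\sharp(A,N)\simeq\check F$ for $F(J)=\Phi^\sharp(A_J,N_J)$.

\emph{Step 2: the same holds for $\Phi$.} Let $S$ be a polynomial ring over $\Z[M]$, and let $\gamma_j\in\CG(S_{\lambda_j},N_{\lambda_j})$. These elements are defined at a finite level. So Lemma \ref{toric} gives $\gamma_j=\delta_{j-1}^{-1}\delta_j$ with $\delta_j\in\CG(S_{J_j})$. The reductions of the $\delta_j$ modulo $N_{J_j}$ agree at the subdivision points.

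A family of elements of the rings $S_{J_j}/N_{J_j}$ that agree in this way comes from $S/N$. Indeed, let $m\in M_J\setminus N_J$ have nonzero degree in $f$. Then $\nu_\lambda(m)$ vanishes at an end point of $J$ and is negative beyond it. So $m$ cannot occur in the family, unless that end point is the left end of the whole interval, in which case $m\in M$.

Since $S\to S/N$ has a section, we can correct the $\delta_j$ to lie in $\CG(S_{J_j},N_{J_j})$. The intersection of these groups is $\CG(S,N)$. Hence $B\CG(S,N)$ is the iterated fibre product of the spaces $B\CG(S_J,N_J)$.

Now resolve $A$ by such rings $S_\bullet$, and consider
$$\Phi(A_J,N_J)\longrightarrow\fib\big(|B\CG(S_{\bullet,J})|\to|B\CG(S_{\bullet,J}/N_J)|\big)\longleftarrow|B\CG(S_{\bullet,J},N_J)|.$$
By Step 1 and (\ref{rel}), both arrows are equivalences on the whole interval, at subdivision points and at germs. For the presheaf $F$ on the right, we just showed that $\check F$ is its value on the whole interval. So the same holds on the left. Consequently $\Theta(A)\simeq\check\Theta$.

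\emph{Step 3: gluing.} For $\lambda\in\Delta$, the ring $A_\lambda$ is obtained from $A_{\lambda\pm}$ by inverting $u^{\pm1}$, which acts bijectively on the ideal $N_{\lambda\pm}A_{\lambda\pm}$. So $\Theta(A_{\lambda\pm})\simeq\Theta(A_\lambda)$ by Lemma \ref{exc}. All stalks are thus nonempty, and we find a subdivision with points $\theta_j\in\Theta(A_{J_j})$. By the same equivalence, $\theta_{j-1}$ extends a little to the right of $\lambda_j$. There it is homotopic to $\theta_j$ near any point outside $\Delta$, hence at some point of $\Delta$. Gluing at such points gives a point of $\check\Theta$.
\end{proof}

\subsection{Discs}\label{discs}

In a local $L$-domain we require $t$ to be a nonunit. A \emph{monomial} is a constant times a unit. A local $L$-domain $C$ is \emph{valuative} if each of its elements is a monomial or lies in $\bigcap_jt^jC$. The quotient by this ideal is then a valuation ring, whose nonzero elements are monomials.

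\begin{definition}
A \emph{disc} is a local $L$-domain $C$ such that:
\begin{enumerate}
\item $K[z]\subseteq C_t\subseteq K(z)$, for a field $K$ whose nonzero elements are monomials;
\item $C/N$ is a discrete valuation ring;
\item every nonzero $h\in C$ is $ch'$, with $c$ a constant and $h'\in C\setminus N$.
\end{enumerate}
Then $w(h)=\nu(c)$ extends to a valuation of $K(z)$, and $C=\{h\in C_t:w(h)\ge0\}$. Let $\mu(C)\ge1$ be the least degree of a nonzero polynomial in $K[z]$ that is not a monomial. Two monic nonmonomials of this degree are equal or differ by a monomial. That monomial must have larger value than both, so they have the same value $\nu(c_0)$. We call their quotients by $c_0$ the \emph{coordinates} of $C$.
\end{definition}

The units of $C_t$ are the monomials, and $C_t$ is a localization of $K[z]$. So every element of $C$ is a monomial times a polynomial. Also $C/hC$ has no $t$-torsion if $w(h)=0$.

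\begin{lemma}\label{coord}
If $g$ is a coordinate of $C$, every element of $C$ is congruent modulo $gC$ to a monomial or to zero. In particular $\m_C=(N,g)$.
\end{lemma}
\begin{proof}
By division, $h=h_0+qg$ with $q\in C_t$ and $h_0$ a monomial or zero. If $w(h_0)<w(h)$, then $qg=-h_0(1-h/h_0)$ is a monomial. Then so is $g$, which is absurd. Hence $h_0$ and $q$ lie in $C$.
\end{proof}

For a coordinate $g$ and $c\in L_+$, let $C(g,c)$ be the localization of $C[g/c]=C[u]/(cu-g)$ at $(\m_C,u)$. Expanding polynomials in powers of $g$ shows that this is a disc, with the same $\mu$ and the same residue field.

A local $L$-domain $A$ is \emph{modelled} on a local $L$-domain $C$, \emph{in $r$ variables, to precision $\varepsilon$}, if $A/\varepsilon$ is identified with a localization of $(C/\varepsilon)[z_1,\dots,z_r]$ at a prime over $\m_C$, compatibly with constants. Note that dividing a congruence by a constant of value at most $\delta$ lowers its precision by at most $\delta$.

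\begin{proposition}\label{model}
Suppose regular rings of dimension less than $d$ are good. Let $A$ be a local $L$-domain of finite valuative dimension, with $A_t$ regular of dimension less than $d$. If $A$ is modelled on a valuative ring in $r<d$ variables, then $A$ is good.
\end{proposition}
\begin{proof}
We use induction on $r$. If $r=0$, then $A$ is valuative, by repeated division by constants. With $\p=\bigcap t^jA$, the rings $A/\p$, $A_t$ and $A_t/\p$ are good. So $A$ is good by Lemma \ref{exc}.

Let $r>0$. We may take the model to be a valuation ring $V$ whose nonzero elements are monomials. Then $A$ is modelled in $r-1$ variables on a localization of $V[z_1]$, which is valuative or a disc. Only the second case needs proof.

Call $(A,C,\varepsilon)$ a \emph{state} if $A$ satisfies the first hypothesis on $A$ above and is modelled on the disc $C$, in $r-1$ variables, to precision $\varepsilon$. All overrings of $A$ constructed below become localizations of $A_t$ after inverting $t$, so they inherit that hypothesis. Suppose some state is not good, and choose one with $m=\dim A/N$ minimal. Since $A/N$ is good, there is a lifting problem with $\Theta(A)=\emptyset$. Call a ring under $A$ \emph{bad} if $\Theta$ is empty on it. Filtered unions of bad rings are bad.

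\medskip
\noindent\textbf{Claim.} \emph{Let $(A,C,\varepsilon)$ be a bad state with $\dim A/N=m$, and let $0<2\delta<\varepsilon$. It is dominated, compatibly with the models, by a bad state $(A',C',\varepsilon')$ with the same $m$, such that either}
\begin{enumerate}
\item[(a)] $\varepsilon'=\varepsilon$ \emph{and} $C'=C(g,c)$ \emph{with} $\nu(c)>\delta$, \emph{or}
\item[(b)] $\varepsilon'=\varepsilon-2\delta$ \emph{and} $\mu(C')>\mu(C)$.
\end{enumerate}

Grant the claim. Starting with precision $\varepsilon_0$, apply it repeatedly with $\delta=2^{-\mu(C)-2}\varepsilon_0$. The precision never falls below $\varepsilon_0/2$. So the union of the rings $A$ is bad, and it is modelled on the union of the discs, in $r-1$ variables.

The latter union is valuative. If (b) occurs infinitely often, every nonzero polynomial becomes a monomial. Otherwise $\delta$ is eventually constant and only (a) occurs. By Lemma \ref{coord}, an element of $C$ that is not a monomial in $C(g,c)$ is divisible there by $c$. So an element that never becomes a monomial becomes divisible by every power of $t$. This contradicts the induction hypothesis. It remains to prove the claim.

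\medskip
\emph{Step 1: a maximal chain.} For a coordinate $g$, choose $\tilde g\in A$ corresponding to it in $A/\varepsilon$. Then $A/\tilde gA$ has no $t$-torsion, as one checks modulo a constant. So $A[\tilde g/c]=A[u]/(cu-\tilde g)$. Its localization $A(\tilde g,c)$ at $(\m_A,u)$ is modelled on $C(g,c)$ to precision $\varepsilon$, and has the same $m$.

Among the pairs with $\nu(c)\le\delta$, put $(g,c)\le(g',c')$ if $\nu(c)\le\nu(c')$ and $w(g-g')>\nu(c)$. In that case $\tilde g-\tilde g'\in cN$, since $\delta<\varepsilon$. So $A(\tilde g,c)\subseteq A(\tilde g',c')$, whatever the lifts, and this inclusion respects the models to precision $\varepsilon-\delta$.

Choose a maximal chain $(g_i,b_i)$ of such pairs, containing one with $b_i=1$, for which the rings $A_i=A(\tilde g_i,b_i)$ are bad. Put $C_i=C(g_i,b_i)$, with valuation $w_i$. Then $A^*=\bigcup A_i$ is bad, and it is modelled on $C^*=\bigcup C_i$ to precision $\varepsilon-\delta$. If $\nu(b_i)<\nu(b_j)$, then $\m_{C_i}\subseteq NC_j$. So either $C^*$ is one of the $C_i$, or $C^*/N$ is the residue field $k$ of $C$.

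\emph{Step 2: a polynomial of least degree.} By the induction hypothesis, $C^*$ is not valuative. Let $f$ be a nonzero polynomial of least degree $\mu^*\ge\mu(C)$ that is not a monomial in $C^*$. Then $\beta=\sup w_i(f)$ is finite, since otherwise division by $f$ would show that $C^*$ is valuative.

If $\mu^*=\mu(C)$, rescale $f$ to be a coordinate of $C$, and lift it to $\tilde f\in A$. Since $f$ is not a monomial in $C_i$, we have $w(f-g_i)>\nu(b_i)$, and so $w_i(f)=\nu(b_i)$. If $\mu^*>\mu(C)$, choose $i_0$ with $\beta-w_{i_0}(f)\le\delta$ and discard the earlier indices. Rescale $f$ so that $w_{i_0}(f)=0$, and lift it to $\tilde f\in A_{i_0}$.

In both cases we now have $0\le w_i(f)\le\beta\le\delta$. Choose constants $c_i$ of value $w_i(f)$. Then $\tilde f/c_i$ lies in $A_i$ and corresponds to $f/c_i$ to precision $\varepsilon-2\delta$. So Construction \ref{radii} applies to both $(C^*,f)$ and $(A^*,\tilde f)$. By base change, $A^*_\lambda/(\varepsilon-2\delta)$ is a localization of a polynomial ring in $r-1$ variables over $C^*_\lambda/(\varepsilon-2\delta)$. In (\ref{fibre}) we have $\bar C^*=k$, and $\bar A^*$ is regular local of dimension $m-1$.

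\emph{Step 3: descent.} Every polynomial is $\sum h_jf^j$, where each $h_j$ is zero or a monomial of $C^*$. Let $\lambda$ be real and larger than every $\nu(c_i)$. Dividing a nonzero such sum by a term of least $\nu_\lambda$-value gives an element with nonzero image in $C^*_\lambda/N$, by (\ref{fibre}). So the localization of $C^*_\lambda$ at $N$ is valuative, and its localizations at the closed points of $k[u^{\pm1}]$ are discs. In the two remaining cases, $\lambda=\infty$ and $\lambda=\beta=\nu(c_i)$, the ring $C^*_\lambda/N$ is a field and the localization at $N$ is again valuative.

By induction on $r$ and the minimality of $m$, all local rings of all $A^*_\lambda$ are good, except possibly at the maximal ideals of height $m$ of the rings $\bar A^*[u^{\pm1}]$. If none of these were bad, Lemma \ref{closed} and Proposition \ref{descent} would give $\Theta(A^*)\ne\emptyset$. So we obtain a bad state $(A',C',\varepsilon-2\delta)$ dominating $(A,C,\varepsilon)$, at some $\lambda\in\Delta$ larger than every $\nu(c_i)$.

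\emph{Step 4: the two cases.} If $\mu(C')>\mu(C)$, we have (b). Otherwise $\mu^*=\mu(C)$, and some coordinate $g=f-b$ of $C$ is not a monomial in $C'$. Since $f$ is a constant of value $\lambda$ in $C'$, the element $b$ is a monomial of $C$ of value $\lambda$. Write $b=ce$, with $c\in L$ and $e\in C^\times$. Lift $e$ to $\tilde e\in A$ and put $\tilde g=\tilde f-c\tilde e$.

Then $\tilde g/c\in A'$ corresponds to the nonunit $g/c\in C'$. So $A(\tilde g,c)$ maps to $A'$, and is therefore bad. If $\nu(c)\le\delta$, then $(g,c)$ is strictly above our maximal chain. So $\nu(c)>\delta$, and $A(\tilde g,c)$ satisfies (a).
\end{proof}

\begin{proposition}\label{good}
Every regular ring is good.
\end{proposition}
\begin{proof}
We use induction on the dimension $d$; fields are good. Let $R$ be regular local, with regular parameters $x_1,\dots,x_d$ and residue field $k$. Consider regular overrings $R_j$ of finite type over $R$, with an element $t$ such that
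$$(x_1,\dots,x_j)R_j=tR_j,\qquad R_j/t=\big(R/(x_1,\dots,x_j)\big)[z_2,\dots,z_j].$$
The ring $R$ is of type $R_1$. The blow-up of a ring $R_j$ in the regular centre $(t,x_{j+1})$ has two charts of type $R_{j+1}$. By Lemma \ref{blow}, it suffices to treat the local rings of a ring $R_d$.

The ring $R_d[1/t]$ lies over the punctured spectrum of $R$, so it has dimension less than $d$. The remaining local rings are modelled on $k[t]_{(t)}$ in $d-1$ variables, with $L=t^{\Z}$. Proposition \ref{model} applies.
\end{proof}

\subsection{The building}

\begin{lemma}\label{building}
The map $\Phi^\sharp\to(B\CG)^\sharp$ has a section.
\end{lemma}
\begin{proof}
Put $\tau=1/T$. For a domain $A$, let $A^+=A[\tau]_{1+(\tau)}$ and $\CL(A)=G(A^+[T])$. Fix a split maximal torus and an alcove. For the barycentre $x$ of a face of the alcove, with denominator $e$, put
$$\CP_x(A)=\CL(A)\cap\tau^{-x}G(A^+[\tau^{1/e}])\tau^{x}.$$
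For a field $K$, these are the standard parahoric subgroups of $G(K(\tau))$. If $K$ is the fraction field of $A$, then $\CP_x(A)=\CP_x(K)\cap\CL(A)$. So we can define
$$\mathcal B(A)=\operatorname*{hocolim}_x\ \CL(A)/\CP_x(A).$$
The space $\mathcal B(K)$ is the Bruhat--Tits building, which is contractible \cite{BT}.

If $V$ is a valuation ring of $K$, then $\mathcal B(V)=\mathcal B(K)$. Indeed, the maps on cosets are injective. The chambers through a panel of the alcove form a copy of $\BP^1(K)=\BP^1(V)$, on which the corresponding $SL_2(V)$ is transitive. Any two chambers are joined by a gallery, so the maps are surjective.

For any ring $A$, take its canonical polynomial resolution, and invert in each degree the elements that become units in $A$. The result $S_\bullet$ is still a resolution: the matching objects are finite limits of quotients of the terms, so they commute with this localization. Define $\Xi(A)$ to be the realization of the homotopy quotients
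\begin{equation}\label{Xi}
\mathcal B(S_\bullet)_{h\CG(S_\bullet)}=\operatorname*{hocolim}_x\big(\CG(S_\bullet)\backslash\CL(S_\bullet)\big)_{h\CP_x(S_\bullet)}.
\end{equation}
This functor commutes with filtered colimits, and Lemma \ref{zar} gives maps $\Xi\to\Phi\to B\CG$. It suffices to show that the composite is an equivalence on a valuation ring $V$. Since $\mathcal B(V)$ is contractible, by (\ref{Xi}) it is enough that $F(S_\bullet)\to F(V)$ be an equivalence, for $F=\CP_x$ and for $F=\CG\backslash\CL$.

Let $(B,\m)$ be one of the local rings $S_j$ or $V$, and let $k$ be their common residue field. We claim that the fibre of $F(B)\to F(k)$ over the base point is naturally $(\m B^+)^{\dim G}$. For $\CP_x$, use the big cell: the coordinate at a root $\alpha$ ranges over $\tau^{\lceil-\alpha(x)\rceil}\m B^+$, and the torus coordinates range over $1+\m B^+$. For $\CG\backslash\CL$, an element of the fibre defines a torsor on $\BP^1_B$, which is trivial by (C2). Since $\CG(B)\cap G(B^+)=1$, the fibre is $\ker(G(B^+)\to G(k^+))$, and the big cell applies again.

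Next, $F(S_0)\to F(k)$ is onto. Indeed, $\CL(k)$ is generated by root elements, and $\CP_x(k)$ by its root elements and the $k^+$-points of the torus \cite{BT}. By translation, the claim describes every fibre. Finally, $S_\bullet^+\to V^+$ is a resolution, by the same localization argument as above. Hence so is $\m S_\bullet^+\to\m V^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lindel}]
By Proposition \ref{good} and Lemma \ref{building}, the map $\Phi(R)\to(B\CG)^\sharp(R)$ has a section. Let $K$ be the fraction field of $R$.

An element $\gamma\in\CG(R)$ gives a loop in $(B\CG)^\sharp(R)$. This loop comes from some $\gamma'\in\CG(S_0)$, where $S_0$ is a polynomial ring over $\Z$. Evaluating at $K$ shows that $\gamma'$ maps to $\gamma$. So (C3) gives (2).

Let $\mathcal T(A)$ be the groupoid of Zariski locally trivial $G$-torsors over $A[T]$ with a section along $T=0$. By (C1), $\mathcal T^\sharp\simeq(B\CG)^\sharp$. So $\mathcal T^\sharp(R)$ is connected, and a torsor $\CE$ as in (1) is joined to the trivial one by a path in it. Evaluate this path at $K$ and at the valuation rings $R_\p$, for $\p$ of height one. We get a section of $\CE$ over $K[T]$ that is defined over each $R_\p[T]$. Since $\CE$ is affine and $R=\bigcap R_\p$, it is defined over $R[T]$.
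\end{proof}

\section{Homotopy}\label{homot}

\begin{definition}\label{moves}
Let $\CE(P)$ be the group of permutations of $Q(P)$ generated by the following \emph{moves}.
\begin{enumerate}
\item[(i)] $(s,f,g)\mapsto\big(s+f(p),\,f,\,g+(1-2s-f(p))p\big)$, for $p\in P$.
\item[(ii)] $(s,f,g)\mapsto\big(s,(1+\phi)(f,g)\big)$, where $\phi\in\operatorname{End}(P^*\oplus P)$, $\phi^2=0$, and $1+X\phi$ preserves the form $f(g)$ over $A[X]$.
\end{enumerate}
\end{definition}

The group $G=\mathrm{Spin}_{2n+1}$ acts on $Q_{2n}$ over $\Z$, and $Q_{2n}=G/\mathrm{Spin}_{2n}$ \cite{As}. The long root elements act by moves (ii). The short root elements act by moves (i) with $p$ a multiple of a basis vector, and by their mirror images, in which $f$ and $g$ are interchanged. By the commutator formula in type $B_2$, a mirror image with parameter $bc$ is a product of moves with parameters $\pm b$, $\pm c$, $\pm bc^2$.

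\begin{theorem}\label{orbit}
Let $A$ be regular and $P$ projective of rank $n\ge2$. Then every $H\in Q(P[T])$ lies in $\CE(P[T])\,H(0)$. Consequently $\pi_0(Q(P))=Q(P)/\CE(P)$, and two points in the same class are joined by a single homotopy.
\end{theorem}
\begin{proof}
Over a local ring, $E_G$ is transitive on $Q_{2n}$. Indeed, if no $f_i$ or $g_i$ is a unit, then $1-2s$ is a unit, and a short root element makes $g_1$ a unit. So by symmetry assume that $f_1$ is a unit. A short root element makes $s=0$. Long root elements clear $f_i$ and $g_i$ for $i>1$, which forces $g_1=0$. A last short root element clears $f_1$. Hence the $\mathrm{Spin}_{2n}$-torsor $G\to Q_{2n}$ is Zariski locally trivial.

Let $\m$ be a maximal ideal of $A$. Apply Theorem \ref{lindel}(1) to the simple factors of $\mathrm{Spin}_{2n}$. It follows that $H$ lifts to $G(A_\m[T])$. So $H=\sigma(T)H(0)$ with $\sigma\in\CG(A_\m)$, and $\sigma$ is elementary by Theorem \ref{lindel}(2). All this holds over $A_a$ for some $a\notin\m$ with $P_a$ free.

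Consider
$$\mathfrak b=\{b\in A:\ H(T+bU)\in\CE(P[T,U])\,H(T)\}.$$
The substitutions $U\mapsto cU$ and $T\mapsto T+b'U$ show that $\mathfrak b$ is an ideal. For large $k$, root elements with parameters in $a^kA[T,U]$ are products of moves of $Q(P[T,U])$. Applying (C4) to $\sigma(T+U)\sigma(T)^{-1}$, we see that $\mathfrak b$ contains a power of $a$. So $\mathfrak b=A$, and setting $T=0$ proves the first assertion. For the rest, multiply the parameters of a product of moves by $T$.
\end{proof}

\section{The Involution}\label{invol}

Here $A$ is a noetherian domain and $P$ has rank $n\ge2$. There is no condition on $\dim A$. We construct a map $\chi:Q(P)\to E(P)$ that turns the involution $\Gamma$ into negation.

Fix $g_0\in P$ vanishing at no prime of height less than $n$. We view $M\in\Lambda^2P^*$ as an alternating map $P\to P^*$. Where $g\in P$ does not vanish, the elements $Mg$ generate the bundle $g^\perp\subset P^*$, of rank $n-1$.

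\begin{lemma}\label{segre}
Let $f,f'$ be lifts of an orientation of $I$, whose residuals $J,J'$ have height at least $n$. If $f\equiv f'\pmod{s^6}$ for some $s\in I$, then $[J,f]=[J',f']$.
\end{lemma}
\begin{proof}
We may assume $s\ne0$. Call $a\in I$ \emph{transverse} if $a\ne0$ and $a\equiv f(g_0)\pmod{I^2}$.

First suppose $f'=f+a^2h$, with $a$ transverse and $h\in P^*$. Choose $y\in JJ'$ with $y\equiv1\pmod I$. Since $yI\subseteq f(P)$, we have $f(g)=ay$ for some $g\equiv g_0\pmod{IP}$. Then $f'(g)=ay'$, where $y'=y+ah(g)$. For $M\in(yy')^2\Lambda^2P^*$ put
$$F=f+Mg,\qquad F'=f'+Mg.$$
Then $F(g)=ay$ and $F'(g)=ay'$.

On $V(yy')$, which is disjoint from $V(I)$ and contains $V(JJ')$, the maps $F,F'$ agree to second order with $f,f'$. Outside $V(yy')$, both $F(P)$ and $F'(P)$ contain $a$, so they coincide. Hence
$$F(P)=J\cap K,\qquad F'(P)=J'\cap K,$$
for an ideal $K$ that contains $a$ and is comaximal with $yy'$. Moreover $F\equiv F'\pmod{K^2}$.

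On $V(a)\cap D(y)$ the element $yy'$ is invertible. On the part of this set where $g\ne0$, the map $f$ is a section of $g^\perp$. By Lemma \ref{moving} over $A/a$, we can choose $M$ so that the zeros of $F$ on that part have height at least $n$ in $A$. The remaining zeros lie in $V(I)$ and are zeros of $g_0$. So $\hgt K\ge n$, and $[J,f]=-[K,F]=[J',f']$.

In general, take a transverse $a_1$ and put $a_2=a_1+s^2$. If $a_2=0$, the first case applies. Otherwise $a_2$ is transverse, and $s^6\in(a_1^2,a_2^2)$. So there is $f''$ with $f''\equiv f\pmod{a_1^2}$ and $f''\equiv f'\pmod{a_2^2}$. On $V(a_1a_2)$ its residual is supported in $V(JJ')$. By Lemma \ref{moving}, we can alter $f''$ modulo $a_1^2a_2^2$ so that its residual has height at least $n$. Now apply the first case twice.
\end{proof}

\begin{definition}
Let $v=(s,f,g)\in Q(P)$. By Lemma \ref{moving}, there is a lift $f'\equiv f\pmod{s^6}$ of $(\BI(v),f)$ whose residual $J'$ has height at least $n$. Put $\chi(v)=-[J',f']$. This is well defined by Lemma \ref{segre}.
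\end{definition}

\begin{proposition}\label{chi}
The map $\chi$ has the following properties.
\begin{enumerate}
\item If $\hgt\BI(v)\ge n$, then $\chi(v)=[\BI(v),f]$.
\item $\chi(v)$ is determined by $s$ and $f$ modulo $s^6$. It is also determined by $\BI(v)$ and $f$.
\item $\chi(\Gamma v)=-\chi(v)$.
\item $\chi$ is invariant under $\CE(P)$.
\end{enumerate}
In particular, if $A$ is regular, $\chi$ induces a map $\pi_0(Q(P))\to E(P)$.
\end{proposition}
\begin{proof}
Part (1) and the first half of (2) are clear. To compare two choices $s,s'$ for the same $\BI(v)$ and $f$, choose $f'\equiv f\pmod{(ss')^6}$.

(3) If $f(P)$ is $0$ or $A$, the assertion follows from the definition and (1). Otherwise we use moves (i), which change neither side, by (2). Since $1-2s$ is a unit modulo $f(P)$, we can arrange $g\equiv g_0\pmod{f(P)}$. By a further move with $p\in f(P)P$, we can arrange $s\ne0,1$.

As in Lemma \ref{segre}, there are $M_1,M_2\in\Lambda^2P^*$ such that $\BI(s,f+M_1g,g)$ and $\BJ(s,f+M_2g,g)$ have height at least $n$. Only $M_1$ modulo $s$ and $M_2$ modulo $1-s$ matter. So we may take $M_1\equiv0\pmod{(1-s)^6}$ and $M_2\equiv0\pmod{s^6}$. Put $F=f+(M_1+M_2)g$ and $v'=(s,F,g)$. Computing $\chi(v)$ with $f+M_2g$ and $\chi(\Gamma v)$ with $f+M_1g$, we get
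$$\chi(v)+\chi(\Gamma v)=-[\BJ(v'),F]-[\BI(v'),F]=0.$$

(4) Moves (i) preserve $\chi$, by (2). For a move (ii), choose $e\in(s^6)$ with $1-e\in((1-s)^6)$. Then $1+\phi=(1+e\phi)(1+(1-e)\phi)$. By (2), the first factor preserves $\chi$ and the second preserves $\chi\circ\Gamma$. Now use (3).

The last assertion follows from Theorem \ref{orbit}.
\end{proof}

\section{The Group Structure on $\pi_0(Q_{2n})(A)$}\label{group}

Let $A$ be regular of dimension $d$, with $n\ge2$ and $2n\ge d+2$. With Theorem \ref{orbit} at hand, the construction of the addition in \cite[\S6]{MM1} applies to $A$. We include it for completeness.

\begin{proposition}\label{addition}
The rule {\rm(\ref{rule})} makes $\pi_0(Q_{2n})(A)$ an abelian group, and $\zeta$ induces a surjective homomorphism $\rho:E^n(A)\sur\pi_0(Q_{2n})(A)$.
\end{proposition}
\begin{proof}
We omit orientations from the notation. Let $J$ be an ideal of height at least $n$, so that $\dim A/J\le n-2$.

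Every class has a representative of height at least $n$ that is comaximal with $J$. Indeed, the class of $v$ is determined by $(\BJ(v),f)$, because $\Gamma$ respects homotopy. So we may alter $f$ modulo $\BJ(v)^2$ and take the new residual $K$ of $\BJ(v)$. By Lemma \ref{moving} over $A/J$, we can make $K+J=A$. A further alteration modulo $J\BJ(v)^2$ makes $\hgt K\ge n$.

Next, let $J$ be oriented, and let $K_0,K_1$ be comaximal with $J$, with $\zeta(K_0)=\zeta(K_1)$. By Theorem \ref{orbit}, they are the ends of a single homotopy $H=(s,f,g)$. Since $\dim(A/J)[T]<n$, we can alter $f$ modulo $T(1-T)(1-s)^2$ so that it has no zeros on $V(J[T])$ where $T(1-T)(1-s)\ne0$. The new residual $\mathcal K$ of $\BJ(H)$ is comaximal with $J[T]$ and specializes to $K_0$ and $K_1$. So $\mathcal K\cap J[T]$ shows that $\zeta(K_0J)=\zeta(K_1J)$.

By these two facts, (\ref{rule}) is a well defined operation. It is commutative and associative, with identity $\zeta(A)$. A surjection $f:A^n\sur I$ has class $\zeta(A)$, by the linear homotopy from $(0,f,0)$ to $(0,e_1^*,0)$. So residuals of height at least $n$ provide inverses, and $\zeta$ kills the relations of $E^n(A)$.
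\end{proof}

\subsection{The Euler class groups}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{chi}, we have a map $\chi:\pi_0(Q_{2n})(A)\to E^n(A)$ with $\chi\zeta(I,\omega)=[I,\omega]$ whenever $\hgt I\ge n$. By (\ref{rule}) it is a homomorphism. So $\chi\rho$ is the identity, and the surjection $\rho$ is an isomorphism.
\end{proof}

\begin{example}\label{sharp}
Let $A=\R[x_1,\dots,x_n,y_1,\dots,y_n]/(\sum x_i^2+\sum y_i^2-1)$, so that $2n=d+1$. The ideals $I=(x_1,\dots,x_n)$ and $J=(y_1,\dots,y_n)$ are comaximal of height $n$. Orient them by these generators. Both have class $\zeta(A)$, so (\ref{rule}) would force $\zeta(IJ)=\zeta(A)$.

A point $v=(s,f,g)$ gives a map $(f,2s-1):S^{2n-1}\to\R^{n+1}\setminus0$. Its class in $\pi_{2n-1}(S^n)$ is a homotopy invariant of $v$. Under the Pontryagin construction, this class corresponds to the real locus of $\BI(v)$, framed by $f$. For $IJ$ that locus is the standard framed link of two $(n-1)$-spheres, which represents the Whitehead square up to sign. The Whitehead square is nonzero unless $n=1,3,7$ \cite{Ad}.
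\end{example}

\subsection{The Homotopy Conjecture}

Write $A\langle T\rangle$ for the localization of $A[T]$ at the monic polynomials. We quote three results, which need no regularity. In each, $A$ is noetherian of dimension at most $d$, with Jacobson radical $\mathfrak r$, and $P=P_1\oplus A$ has rank $n$ with $2n\ge d+3$. The ideals $I$ and $I_1$ have height $n$.
\begin{enumerate}
\item[(S1)] If $I\subseteq A$ and $[I,\omega]=0$ in $E(P)$, then $\omega$ lifts to a surjection $P\sur I$ \cite[Theorem 7.6]{MM2}.
\item[(S2)] Let $\hgt\mathfrak r\ge n-1$ and $I_1+\mathfrak r[T]=A[T]$. If a surjection $P[T]\sur I_1/I_1^2$ lifts to a surjection onto $I_1A\langle T\rangle$, then it lifts to a surjection onto $I_1$ \cite[\S4]{BK}.
\item[(S3)] Let $I,I_1\subseteq A[T]$, with $J=I\cap A\subseteq\mathfrak r$ and $I_1+(J^2T)=A[T]$. Suppose $F:P[T]\sur I\cap I_1$ agrees modulo $I_1^2$ with a surjection onto $I_1$. Then $F$ agrees modulo $I^2T$ with a surjection onto $I$ \cite[\S4]{BK}.
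\end{enumerate}

\begin{proof}[Proof of Theorem \ref{mainNori}]
We follow the reductions of \cite{BK}. Let $\varphi:P[T]\sur I/I^2T$ be given, and put $J=I\cap A$. By Theorem \ref{lindel}(1) for the special linear groups and by Quillen patching \cite{Q}, projective modules over $B[T]$ are extended, for every regular ring $B$.

We first reduce to the case $J\subseteq\mathfrak r$. Suppose $\varphi$ has a surjective lift $\Psi$ over $A_{1+J}[T]$, hence over $A_{1+a}[T]$ for some $a\in J$. Over $A_{a(1+a)}[T]$, both $\Psi$ and $\varphi(0)$ are surjections onto the ring, and they agree at $T=0$. Since $\ker\Psi$ is extended, $\Psi\alpha=\varphi(0)$ for an automorphism $\alpha$ with $\alpha(0)=1$. By Quillen's splitting lemma, $\alpha=\alpha_1\alpha_2$, where $\alpha_1\equiv1\pmod{aT}$ is defined over $A_{1+a}[T]$ and $\alpha_2\equiv1\pmod T$ is defined over $A_a[T]$. Then $\Psi\alpha_1$ and $\varphi(0)\alpha_2^{-1}$ patch to a surjective lift of $\varphi$.

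So assume $J\subseteq\mathfrak r$. We have $\hgt J\ge n-1$, and so $\dim A/J\le n-2$. By Serre's theorem, $P=P_1\oplus A$. Apply Lemma \ref{moving} first over $(A/J)[T]$ and then over $A[T]$. We get a lift $F$ of $\varphi$ with
$$F(P[T])=I\cap I_1,\qquad I_1+(J^2T)=A[T],\qquad\hgt I_1\ge n.$$
We may assume $I_1\ne A[T]$. Choose $s\in(J^2T)$ with $1-s\in I_1$, and complete it to a point $H=(s,F,g)\in Q(P[T])$.

The ring $A\langle T\rangle$ is regular of dimension at most $d$. Over it, $H(XT)$ is a homotopy from $H(0)$ to $H$, and $\BJ(H(0))$ is the unit ideal. By Proposition \ref{chi},
$$[I_1A\langle T\rangle,F]=\chi(\Gamma H)=\chi(\Gamma H(0))=0.$$
Now (S1) over $A\langle T\rangle$, followed by (S2) and (S3), gives a surjection $P[T]\sur I$ lifting $\varphi$.
\end{proof}

\appendix
\section{Preliminaries on Sheaves}

The rh-topology on schemes of finite type over $\Z$ is generated by Zariski coverings and abstract blow-ups. The latter are the coverings $Y\sqcup Z\to X$ with $Z$ closed and $Y\to X$ proper and an isomorphism outside $Z$.

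Let $F$ be a functor from rings to spaces that commutes with filtered colimits. We write $F^\sharp$ for the rh-hypersheafification of $X\mapsto F(\mathcal O(X))$, extended by limits to quasi-compact quasi-separated schemes. It takes Zariski squares and abstract blow-up squares to cartesian squares \cite{Vo}, and so it does not see nilpotents. Valuation rings form a conservative family of points for this topology \cite{GK}. Hence $F^\sharp(V)=F(V)$ for a valuation ring $V$, and a map $F\to F'$ that is an equivalence on valuation rings induces an equivalence $F^\sharp\simeq F'^\sharp$.

We use two facts on spectral spaces from \cite[\S3]{CM}. In finite Krull dimension, a map of sheaves of spaces is an equivalence if it is so on stalks. Also, the sections of a sheaf over a cofiltered limit of spectral spaces are the colimit of the sections. The next argument is taken from \cite{EHIK}.

\begin{lemma}\label{valtest}
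Let $A$ have noetherian spectrum and finite valuative dimension. Let $F\to F'$ be a map of presheaves of spaces on $A$-schemes. Suppose both take affine cofiltered limits to colimits, and take Zariski and abstract blow-up squares to cartesian squares. If the map is an equivalence on the empty scheme and on valuation rings, then it is an equivalence on $\Spec A$.
\end{lemma}
\begin{proof}
We treat all $X$ of finite type over $A$, by induction on valuative dimension. Using closed coverings, we may assume that $X$ is integral. For a blow-up $X'\to X$ in a nonzero ideal of finite type, the centre and its preimage have smaller valuative dimension. So $F(X)\to F'(X)$ is a base change of $F(X')\to F'(X')$. In the colimit over $X'$, the latter becomes the map on global sections of two sheaves on the Riemann--Zariski space of $X$. That space is spectral of finite dimension, and the stalks are the values on valuation rings.
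\end{proof}

\begin{lemma}\label{closed}
Let $\Theta$ be a sheaf of spaces on a noetherian spectral space of finite dimension. If all its stalks are nonempty, and those at nonclosed points are contractible, then $\Theta$ has a global section.
\end{lemma}
\begin{proof}
Take sections over open sets $U$ and $U'$. The nonclosed points in $U\cap U'$ form a spectral space, on which the two sections are homotopic. This space is the limit of the open sets $(U\cap U')\setminus Z$, for finite sets $Z\subseteq U\cap U'$ of closed points. So the homotopy extends to one of them. The sections then glue over $U\cup(U'\setminus Z)=U\cup U'$. Now use induction on a finite covering.
\end{proof}

\end{document}
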